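\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\K{{\mathbb K}}
\newcommand\Z{{\mathbb Z}}
\newcommand\m{{\mathfrak m}}
\newcommand\n{{\mathfrak n}}
\newcommand\q{{\mathfrak q}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fc{{\mathfrak c}}
\newcommand\cA{{\mathcal A}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cS{{\mathcal S}}
\newcommand\op[1]{\operatorname{#1}}
\newcommand\p{\partial}
\newcommand\vp{\varphi}

\begin{document}

\title[Poincar\'e function for moduli of mappings]{Poincar\'e function for moduli of mappings: the range of Arnold's conjecture}
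\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Poincar\'e function, left-right equivalence, instability locus, nice dimensions}

\begin{abstract}
According to Arnold's conjecture, the Poincar\'e function that counts moduli of a mapping $(\K^n,0)\to(\K^p,0)$ is rational outside a set of infinite codimension. We decide the conjecture for all but finitely many pairs $(n,p)$: if $|p-n|\ge38$, or if $n$ is large, it fails exactly when $13\le p\le(8n-9)/7$. In this range a theta series enters the Poincar\'e function of every germ with a certain finite jet. Outside it the numbers of moduli are in general eventually periodic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\K=\R$ or $\C$. Changes of coordinates in the source and the target act on the space $J^k(n,p)$ of $k$-jets of mappings $f:(\K^n,0)\to(\K^p,0)$. If $s_k$ is the codimension of the orbit of $j^kf$, then $h_k=s_k-s_{k-1}$ is the number of moduli that first appear in order $k$. The Poincar\'e function of $f$ is
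$$
P(f;z)=\sum_{k\ge1}h_kz^k.
$$
V.\,Arnold asked whether series of this kind are rational outside a set of infinite codimension \cite[Problem 1994-24]{A}. Mappings are among the classification problems on his list.

For general pseudogroup actions, rationality on open sets of jets was proved by R.\,Sarkisyan \cite{S} and by B.\,Kruglikov and V.\,Lychagin \cite{KL}. The full conjecture, with all singular strata of finite codimension, is asserted in \cite[Theorem 3]{K} for algebraic pseudogroups acting transitively on the base. Mappings are a basic instance of this setting, the base being $\K^n\times\K^p$. Here the open stratum has no moduli, and the whole question concerns singular germs. By J.\,Mather \cite{M}, $P(f;z)$ is a polynomial precisely when $f$ is finitely determined. This holds in general in the semi-nice dimensions of A.\,du Plessis and C.\,T.\,C.\,Wall \cite{dP,W2}.

We will see that transitivity does not suffice for rationality. The answer is governed by the dimension of the instability locus of $f$. Our results are these.
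\begin{enumerate}
\item For all $n$ and $p$, a germ of finite singularity type that is stable off a curve has a rational Poincar\'e function (Theorem \ref{T2}).
\item A surface of unstable points can produce the series
$$
\Theta(z)=\sum_{i\ge0}z^{i(i+1)}
$$
in $P(f;z)$, and no perturbation of high order removes it.
\item These two results meet. They give the exact range of the conjecture, apart from finitely many pairs $(n,p)$ (Theorem \ref{T1}).
\end{enumerate}

The series $\Theta$ arises from the integer points of a parabola on which a differential operator drops rank. The idea of encoding Diophantine equations by operators on power series is known, see \cite{DL}. Irrational Hilbert series of non-Noetherian filtrations go back to \cite{CS}.

Section \ref{S1} states the theorems and proves the positive part. Section \ref{S2} contains two algebraic tools. Local models are built in Section \ref{S3}, and in Section \ref{S4} they are placed on a weighted blow-up of a germ. Section \ref{S5} describes what remains open.

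\section{On Arnold's conjecture for mappings}\label{S1}

A set of germs has {\it infinite codimension} if the codimension of the Zariski closure of its image in $J^k(n,p)$ tends to infinity with $k$. Germs may be smooth, analytic or formal.

\begin{theorem}\label{T1}
There is a number $n_0$ such that the following holds whenever $|p-n|\ge38$ or $n\ge n_0$.
\begin{enumerate}
\item[(i)] If $p\le12$ or $7p\ge8n-8$, then for $f$ outside a set of infinite codimension the sequence $h_k$ is eventually periodic. In particular $P(f;z)$ is rational.
\item[(ii)] If $13\le p\le(8n-9)/7$, then there is a real jet of finite order such that for every germ $f$ with this jet
\begin{equation}\label{theta}
P(f;z)=R_1(z)+R_2(z)\Theta(z),\qquad R_1,R_2\in\C(z),\quad R_2\ne0.
\end{equation}
\end{enumerate}
\end{theorem}

By Fabry's gap theorem, the unit circle is a natural boundary of any function of the form \eqref{theta}. So in case (ii) Arnold's conjecture fails, and \cite[Theorem 3]{K} does not hold as stated. An explicit instance is $(n,p)=(51,13)$. The results of \cite{S,KL} on open strata are not affected.

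\subsection{The instability locus}

The numbers $s_k$ depend only on the Taylor series and do not change under complexification. We therefore work over $\C$, keeping the constructed jets real. Put $\ell=p-n$. Let $O=\C[[x_1,\dots,x_n]]$ and $A=\C[[y_1,\dots,y_p]]$ have maximal ideals $\m$ and $\m_A$, and let $A$ act on $O$ through $f$. Define
$$
M(f)=O^p/df(O^n),\qquad N(f)=M(f)/L(f),\qquad T^1(f)=M(f)/\m_AM(f),
$$
where $L(f)$ is the image of $A^p$. The projection $\vp:M(f)\to N(f)$ is $A$-linear, but $N(f)$ is in general not an $O$-module. Put $\tau(f)=\dim_\C T^1(f)$. We also need
$$
M^\circ=O^p/df(\m O^n),\qquad N^\circ=M^\circ/(\text{image of }\m_AA^p).
$$
If $F_k$ is the image of $\m^kO^p$ in $N^\circ$, then
\begin{equation}\label{sk}
\dim_\C N^\circ/F_{k+1}=s_k+p .
\end{equation}

A point is {\it critical} if $df$ is not onto there. We use the following classical facts \cite{M,W1}.
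\begin{itemize}
\item If $\tau(f)<\infty$, the above modules are finite over $A$. For analytic $f$ the support of $N(f)$ is the {\it instability locus}. It consists of the $y$ for which $\C^p\to\bigoplus_xT^1(f,x)$ is not onto, the sum being over the critical points above $y$.
\item The contact orbit of a critical germ has codimension $\tau-\ell$. Contact classes are determined by the local algebra $O/\m_AO$.
\item The codimension of $\{\tau\ge j\}$ tends to infinity with $j$ (Tougeron).
\end{itemize}

For $1\le j\le p+1$ the condition $\tau\ge j$ defines an algebraic set $S_j\subset J^{p+1}(n,p)$. Let $c_j=\op{codim}S_j+\ell\ge1$. Let $\Pi$ be the union, over all $j$, of the components of $S_j$ of codimension less than $j-\ell$. This is a closed contact invariant set of non-simple jets. Mather's computation of the nice dimensions \cite{M,R} gives $\op{codim}\Pi\ge\sigma$, where
$$
\sigma=6\ell+8\ \ (\ell\ge0),\qquad \sigma=8\ \ (\ell=-1,-2),\qquad \sigma=7-\ell\ \ (\ell\le-3).
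$$
Define $d(n,p)$ as the maximum of $0$ and the numbers
\begin{equation}\label{dnp}
\min(p,\ j_1+\dots+j_r-1)-c_{j_1}-\dots-c_{j_r},\qquad r\ge1,\quad 1\le j_a\le p+1.
\end{equation}

\begin{theorem}\label{T2}
Let $n,p$ be arbitrary. If $\tau(f)<\infty$ and the Krull dimension of $N(f)$ is at most one, then $h_k$ is eventually periodic. If $d(n,p)\le1$, these assumptions hold outside a set of infinite codimension.
\end{theorem}

We first relate $d(n,p)$ to the instability locus.

\begin{lem}\label{Lcount}
Let $U_r\subset J^{p+1}(n,p)^r$ be the set of unstable $r$-tuples of critical jets. Then $rn-(r-1)p-\op{codim}U_r\le d(n,p)$. For the subset of tuples with no entry in $\Pi$, the corresponding number is negative.
\end{lem}

\begin{proof}
Sort the tuples $(f_a)$ by $j_a=\min(\tau(f_a),p+1)$, and put $j=\sum j_a$. Each sort has codimension at least $\sum(c_{j_a}-\ell)$.

Suppose $j\le p$, and multiply $f_a$ by a matrix $E_a\in GL_p(O)$. Then $T^1(E_af_a)\simeq T^1(f_a)$, and the basis of $\C^p$ goes to the columns of $E_a^{-1}$. This gives a submersion from the group of jets of such matrices to $(\bigoplus T^1(f_a))^p$. So in each orbit of this group the unstable tuples have codimension at least $p-j+1$.

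Since $rn-(r-1)p=p-r\ell$, we obtain the bound \eqref{dnp} for all $j$. Off $\Pi$ one may replace $c_{j_a}$ by $j_a$, which makes it negative.
\end{proof}

\begin{lem}\label{Lgen}
Every jet has a polynomial extension $f$, real if the jet is real, such that $\tau(f)<\infty$, $\dim N(f)\le d(n,p)$, and above each nonzero point of the instability locus there is a point at which the jet of $f$ lies in $\Pi$.
\end{lem}

\begin{proof}
First extend to a $k$-jet that forces $\tau<\infty$. Then add a generic polynomial with terms of degrees $k+1,\dots,k'$. For $k'\gg k$ such polynomials have arbitrary $(p+1)$-jets at any $p+1$ distinct nonzero points. An unstable multi-germ contains an unstable one with at most $p+1$ branches. Now Lemma \ref{Lcount} and the theorem on the dimension of fibers apply.
\end{proof}

\begin{lem}\label{Ld}
{\rm(a)} $d(n,p)\le\max(0,n-\sigma)$.

{\rm(b)} For fixed $\ell$ we have $n-d(n,p)\to\infty$ as $n\to\infty$.

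{\rm(c)} $d(n,p)\le1$ if $\ell\le-38$ and $p\le12$, or if $\ell\ge38$ and $p\le8\ell+8$.
\end{lem}

\begin{proof}
(a) If \eqref{dnp} is positive, then $c_{j_a}<j_a$ for some $a$, and so $c_{j_a}\ge\sigma+\ell$.

(b) Germs whose differential has an $i$-dimensional kernel have codimension $i(i+\ell)$. They are contact equivalent to suspensions of germs in $i$ variables. By Tougeron's theorem, for each $C$ there is thus a $j_0$, independent of $n$, such that $c_j>C$ for $j>j_0$. Hence $d(n,p)\le\max(p-C,Cj_0)$.

(c) Suppose \eqref{dnp} is at least $2$. As $2(\sigma+\ell)>p$, at most one entry has $c_{j_a}<j_a$. So there is a $j$ with $c_j\le p-2$ and $c_j\le j-3$. Let $f$ be a generic germ in a component of $S_j$ of minimal codimension. We reach a contradiction by showing that $\tau(f)\le c_j+1$.

Let $\ell\le-38$, so that $c_j\le10$. Germs of rank at most $p-2$ have codimension $4-2\ell>c_j-\ell$. Hence $f$ is contact equivalent to a suspension of a function, generic in a set of codimension $c_j-1\le9$ in $\m^2$. Functions of modality greater than one have codimension at least $10$ \cite[\S15]{AGV}. The others lie in $\mu$-constant strata of codimension at least $\mu-2$. Thus $\tau\le\mu\le c_j+1$.

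Let $\ell\ge38$, so that $c_j\le8\ell+6$. We check below that ideals of colength $8$ in $O$ depend on at most $7(n-1)$ parameters. Then the germs whose local algebra has dimension at least $8$ have codimension at least $7p-7(n-1)=7\ell+7$. So the local algebra of $f$ has dimension at most $7$. Such algebras form finitely many families with at most one parameter \cite{P,O}. Thus the contact orbit of $f$ has codimension at most one in the component, that is, $\tau\le c_j+1$.

It remains to count the ideals. Each superfluous variable adds $7$ parameters, so we may take $n$ equal to the embedding dimension $e$. For $e\le2$ see \cite{B}; the case $e=7$ is trivial. For the Hilbert function $(1,e,1,\dots,1)$ we may assume that the powers $x_1^2,\dots,x_1^{8-e}$ span the square of the maximal ideal. After subtracting polynomials in $x_1$ from the other variables, the relations are $x_1x_a=0$ and $x_ax_b=c_{ab}x_1^{8-e}$ for $a,b>1$. This gives at most $(e-1)(7-e)+\binom e2\le7(e-1)$ parameters.

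In the other cases we add the dimension of the family of initial ideals, found in \cite[\S3]{CEVV}, and the number of possible higher terms in their generators:
$$
\begin{array}{c|c|c|c|c|c}
(1,3,4)&(1,4,3)&(1,5,2)&(1,3,3,1)&(1,3,2,2)&(1,4,2,1)\\ \hline
8&21&26&9+3&4+8&11+8
\end{array}
$$
The last case is $(1,3,2,1,1)$, where the initial ideals form an irreducible family of dimension $6$. They have four quadratic generators and at most one cubic generator, which is absent generically. This gives at most $6+8$ or $5+9$. All these numbers are at most $7(e-1)$.
\end{proof}

\subsection{The rational range}

Theorem \ref{T1}(i) follows from Theorem \ref{T2} and Lemma \ref{Ld}(c). Indeed, $7p\ge8n-8$ means $p\le8\ell+8$, and case (i) does not occur for $|\ell|<38$ and large $n$.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $M=M^\circ/\op{Ann}_A(N^\circ)M^\circ$. This $O$-module is finite over $A$ and has dimension at most one. Write $N^\circ=M/L$. By \eqref{sk} we have to study $l_k=\dim_\C M/(L+\m^kM)$.

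Dividing $M$ by its largest submodule of finite length changes $l_k$ by a bounded monotone sequence. So we may assume that $M$ is free of finite rank over $\C[[y]]$ for some $y\in\m_A$. Choose $x\in\m$ and $k_0$ with $\m^{k_0+k}M=x^k\m^{k_0}M$ for all $k\ge0$. Then $l_{k_0+k}$ is the least order in $y$ of the maximal minors of a matrix whose columns generate $L$ and $x^k\m^{k_0}M$. The columns can be chosen so that each minor $a_k$ is a fixed polynomial in the entries of the matrix of $x^k$. Thus for $k\gg0$
$$
a_k=\sum_ip_i(k)\lambda_i^k,\qquad \lambda_i=b_iy^{r_i}(1+\cdots),\quad b_i\in\C^*,
$$
where the $\lambda_i$ and the coefficients of the polynomials $p_i$ are Puiseux series.

Group the terms as $a_k=\sum_ry^{rk}a_{r,k}$ according to the value of $r_i$. The coefficient of any power of $y$ in $a_{r,k}$ has the form $\sum_iq_i(k)b_i^k$ with $q_i\in\C[k]$. Let $T$ be a common period of those ratios $b_i/b_j$ that are roots of unity, and fix a residue class of $k$ modulo $T$. By the Skolem--Mahler--Lech theorem \cite{L}, each coefficient either vanishes on the class or has finitely many zeros in it. Therefore $a_{r,k}$ either vanishes on the class or has eventually constant order.

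It follows that $l_k$ is eventually linear on each class. Its differences are bounded by $\dim_\C\m^kM/\m^{k+1}M$, which is bounded. So they are eventually periodic.

For the second claim, the assumptions say that $\tau(f)\le c$ and $\dim_\C N(f)/yN(f)\le c$ for some $c$ and some linear form $y$. By Nakayama's lemma the last inequality can be tested modulo $\m_A^{c+1}$, and $\tau\le c$ implies $\m^cM(f)\subset\m_AM(f)$. For fixed $c,y$ we thus have a Zariski open condition on a finite jet. If $d(n,p)\le1$, then by Lemma \ref{Lgen} every jet has an extension that satisfies one of these conditions. Apply this to a jet in each component of the Zariski closure of the exceptional set in $J^k(n,p)$. We see that the codimension of this closure increases at some higher order.
\end{proof}

\section{Two tools for computing the Poincar\'e function}\label{S2}

\subsection{An example in two variables}

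In $R=\C[[s,t]]$ let
$$
\alpha=(s^7,\ t^7,\ s^4t^4,\ s^6t^2),\qquad \beta=(s^6t,\ st^6,\ 0,\ s^3t^5),
$$
and $\fa=(\alpha_1,\dots,\alpha_4)$. For a form $H$ in four variables put $DH=\sum_j\beta_j(\p_jH)(\alpha)$. Let $\fc_k$ be the ideal generated by $\fa^k$ and all $DH$ with $\deg H=k$. Then $\fa^k\subset\fc_k\subset\fa^{k-1}$. Since the $\beta_j$ have order at least $7$,
\begin{equation}\label{beta}
(\beta_1,\dots,\beta_4)^j\subset(s^7,t^7)^{j-1}\subset\fa^{j-1}\qquad(j\ge1).
\end{equation}

\begin{lem}\label{Lex}
For $k\ge1$ the dimension of $\fc_k/\fa^k$ is $4k+1$ if $k=i^2+i+1$ for an integer $i\ge0$, and $4k+2$ otherwise.
\end{lem}

\begin{proof}
Both ideals are homogeneous and start in degree $7k$. In a given degree let $[a]$ be the monomial with exponent $a$ at $s$.

In degree $7k$ the ideal $\fa^k$ is spanned by the $[7i]$. The $k+1$ elements $D(\alpha_1^i\alpha_2^j)=i[7i-1]+j[7i+1]$, $i+j=k$, are independent modulo $\fa^k$.

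In degree $7k+1$ a basis of $R/\fa^k$ is $[7i+2]$, $[7i+3]$, $[7i+5]$ for $0\le i<k$. The products of the preceding elements with $s$ and $t$ give exactly the $[7i+2]$. The remaining generators, with $i+j=k-1$, are
$$
D(\alpha_1^i\alpha_2^j\alpha_3)\equiv i[7i+3]+j[7i+5],\qquad
D(\alpha_1^i\alpha_2^j\alpha_4)\equiv[7i+3]+i[7i+5].
$$
This pair has rank $2$, except that the rank is $1$ when $j=i^2$. So this degree contributes $3k$, or $3k-1$ if $k=i^2+i+1$.

In degree $7k+2$ the only monomial outside $\fa^k$ is $[3]\equiv tD(\alpha_2^{k-1}\alpha_4)$. All monomials of higher degree lie in $\fa^k$.
\end{proof}

\subsection{Localization on a weighted blow-up}\label{S22}

Write the target coordinates as $(w_1,\dots,w_m,y_0,\dots,y_{p-m-1})$. Give the $w$'s weight $1$ and the $y_j$ positive weights $d_j$ with $\gcd(d_j)=1$. Let $\cA=\bigoplus_{k\in\Z}A_{\ge k}$ be the Rees algebra of the weight filtration. It is generated over $A$ by $t=1\in\cA_{-1}$, by $w_j\in\cA_1$ and by $\hat y_j=y_j\in\cA_{d_j}$. The quotient $\cA/t\cA$ is the weighted polynomial ring.

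Consider the chart of the weighted blow-up at the point $y^0=(0,\dots,0,1,\dots,1)$:
$$
\kappa':\quad w\mapsto tw,\qquad y_0\mapsto t^{d_0},\qquad y_j\mapsto t^{d_j}(1+\zeta_j)\quad(j\ge1).
$$
It gives a homomorphism $\lambda:\cA\to\tilde A=\C[[t,w,\zeta]]$, equal to $t^{-k}\kappa'^*$ on $\cA_k$.

The ring $\cA[1/\prod\hat y_j]$ has a unit of degree one. Moreover $\tilde A$ is the completion of its degree zero part at the orbit of $y^0$, since this orbit is free and $\{y_0=1\}$ is a slice to it. So the functor $\cN\mapsto\tilde N=\cN\otimes_\cA\tilde A$ is exact on graded modules. We write $\lambda$ also for the maps $\cN_k\to\tilde N$.

Let $B$ be the polynomial ring in $p$ variables of degree one. It acts on $\cN$ through the $p$ target coordinates, regarded as the elements $w_j$ and $t^{d_j-1}\hat y_j$ of $\cA_1$. Through $\lambda$ it acts on $\cH=\bigoplus_{k\ge0}\tilde N$.

\begin{lem}\label{Lcomp}
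Let $\cN$ be a finite graded $\cA$-module such that $\cN/(t,w)\cN$ is supported on the closure of the orbit $\C^*\cdot y^0$. Let $F\subset\cN_{\ge0}$ and $E\subset\cH$ be graded $B$-submodules, of finite codimension in each degree, with $\lambda(F)\subset E$. Suppose $E_k=\lambda(F_k)+\sum_jw_jE_{k-1}$ for $k\gg0$. Then
$$
\sum_{k\ge0}\bigl(\dim_\C\cN_k/F_k-\dim_\C\tilde N/E_k\bigr)z^k
$$
is a rational function.
\end{lem}

\begin{proof}
Let $H_*$ denote Koszul homology with respect to the variables of $B$. The finite graded $\cA$-module $H_*(\cN)$ is killed by the $w_j$ and the $t^{d_j-1}\hat y_j$. So it has a finite filtration by shifts of modules $\cA/\mathfrak p$ of two kinds. Either $\cA/\mathfrak p$ is a quotient of $\C[t]$, or it is the coordinate ring of the closure of $\C^*\cdot y^0$. For both kinds $\lambda$ is bijective in large degrees, the two sides having dimension $0$ and $1$ respectively. By exactness, $H_*(\cN_{\ge0})\to H_*(\cH)$ is bijective in large degrees.

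Let $F'=\lambda^{-1}(E)$ and $C=\cH/(E+\lambda\cN_{\ge0})$. The module $C$ has finite-dimensional components, and $H_0(C)$ vanishes in large degrees. Thus $C$ is finite over $B$, and all of $H_*(C)$ vanishes in large degrees. The exact sequence
$$
0\to F'\to\cN_{\ge0}\oplus E\to\cH\to C\to0
$$
now shows that $H_0(F')\to H_0(E)$ is bijective in large degrees. By the last assumption, $H_0(F'/F)$ vanishes in large degrees, so $F'/F$ is finite over $B$ too. Apply the Hilbert--Serre theorem to the end terms of
$0\to F'/F\to\cN_{\ge0}/F\to\cH/E\to C\to0$.
\end{proof}

\section{Local models}\label{S3}

From now on $(n,p)$ is as in Theorem \ref{T1}(ii). There are three regimes:
$$
\text{I. }\ell\ge38,\ p\ge8\ell+9;\qquad
\text{II. }\ell\le-38,\ p\ge13;\qquad
\text{III. }|\ell|<38,\ n\gg0.
$$
In this section we obtain $\Theta$ with the maximal ideal of the source replaced by another ideal $I$.

\begin{prop}\label{Pmodel}
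There exist a real formal germ $g:(\C^n,0)\to(\C^p,0)$ of the form $(t,w,u,v)\mapsto(t,w,\zeta(t,w,u,v))$, where $t\in\C$ and $w\in\C^m$, an ideal $\fb\subset O$ of finite codimension, and an integer $K$ with the following properties. Put $I=\fb+(u)$ and $\rho=p-\op{rank}dg(0)$.
\begin{enumerate}
\item[(P1)] We have $m>d(n-1,p-1)$ and $1\le\rho\le\sigma+\ell$. There are at least $\min(\rho,\rho-\ell)$ coordinates $u$. The last $\rho$ vectors $\p_{\zeta_j}$ span a complement to the image of $dg(0)$.
\item[(P2)] For $k\gg0$ the monomials of degree $k$ in $u$ span $I^k/\fb I^{k-1}$ over $\C$.
\end{enumerate}
Moreover, for every formal germ $g'$ with $j^Kg'=j^Kg$:
\begin{enumerate}
\item[(P3)] The target coordinate $t$ is not a zero divisor on $N(g')$, and $\fb=(g'^*w)+\Omega'$ for an ideal $\Omega'$ with $\vp(\Omega'M(g'))=0$.
\item[(P4)] The series $\sum_k\dim_\C\bigl(N(g')/\vp(I^kM(g'))\bigr)z^k$ has the form \eqref{theta}.
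\end{enumerate}
\end{prop}

\subsection{Three classes of singularities}

Let $\cP$ be the space of polynomial maps $G=(G^1,\dots,G^\rho):\C^i\to\C^\rho$, $\rho=i+\ell$, whose degree does not exceed a large number depending on $\ell$. Consider the class of maps with zero $1$-jet at the origin such that:
\begin{enumerate}
\item[(A)] for $\ell\ge3$: $i=4$, and the quadratic parts of the $G^a$ span a space of dimension $7$;
\item[(B)] for $\ell\le-3$: $\rho=1$, and the Hessian has corank $4$;
\item[(C)] for $|\ell|\le2$: $i=5$, with no further condition.
\end{enumerate}
Let $S\subset\cP$ consist of the translates $G(x-x_0)$ of these maps. We work near a generic real member of the class. No infinitesimal translation is tangent to the class there, so $S$ is a manifold and $x_0$ is an analytic function on it. The number $\tau$ of the germ at $x_0$ is finite and constant on $S$. Let us compare it with $c=\op{codim}S$.

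(A) Here $c=5\rho+3(\rho-7)-4=8\ell+7$. Seven generic quadrics generate all cubics, since $x_1^2,\dots,x_4^2,x_1x_2,x_3x_4$ already do. So the local algebra $Q$ has Hilbert function $(1,4,3)$. The dual net of quadrics has finite stabilizer in $PGL_4$, because its eight base points include a projective frame. Hence $\dim\op{Der}Q=1+4\cdot3$. The exact sequence $0\to\op{Der}Q\to Q^4\to Q^\rho\to T^1\to0$ gives $\tau=c+6$.

(B) Here $c=11$. After splitting off the squares we get a function of four variables with a nondegenerate cubic part. Its Milnor algebra has dimension $16$, and the function lies in the socle. So $\tau\ge15$.

(C) Here $c=6\rho-5$. Counting in $2$-jets gives $\tau\ge21\rho-5-25-\rho^2\ge c+11$.

Thus in all three regimes
\begin{equation}\label{ct}
p\ge c+2,\qquad\tau\ge c+3.
\end{equation}
By contact invariance, the normal space of $S$ at $G$ is a quotient of $T^1(G)$. Evaluation at $x_0$ maps it onto $\C^\rho$.

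\subsection{The universal module}

We describe germs as sections of a versal family, as in \cite{D}. Let $\cJ=\cP^{p+1}$, with points $(G,G_1,\dots,G_p)$. On $\cJ\times\C^i$, near $x=0$, consider
$$
\cM=\cO^\rho\big/\bigl((G^1,\dots,G^\rho)\cO^\rho+\p_xG\cdot\cO^i\bigr).
$$
This sheaf is finite over $\cJ$, and we regard it also as a coherent sheaf on $\cJ$. Let $\cL$ be the $\cO_\cJ$-submodule generated by $G_1,\dots,G_p$, and let $\vp:\cM\to\cN=\cM/\cL$ be the projection.

A series $G(x,y)\in A\otimes\cP$ defines a formal map $jG:(\C^p,0)\to\cJ$, $y\mapsto(G,\p_{y_1}G,\dots,\p_{y_p}G)$. Suppose that $G(\cdot,0)$ is in our class and that the $\p_{y_j}G(0,0)$ span $\C^\rho$. Then $X_G=\{G=0\}\subset\C^i\times\C^p$ is smooth of dimension $n$. Let $g_G:X_G\to\C^p$ be the projection; the kernel of its differential at $0$ is $\C^i$. The map $\p_{y_j}\mapsto\p_{y_j}G$ identifies
$$
M(g_G)=(jG)^*\cM,\qquad N(g_G)=(jG)^*\cN .
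$$

Let $Z_0\subset\cJ$ be the manifold where $G\in S$ and the classes of the $G_j$ in $T^1(G)$ have rank $\min(p,\tau-1)$. By \eqref{ct},
$$
\op{codim}Z_0=c+\max(0,p-\tau+1)\le p-2 .
$$
By semicontinuity of the sum of the numbers $\tau$ in a fiber, the support of $\cM$ over $S$ is $\{x=x_0\}$. So $\cM|_{Z_0}$ is locally free of rank $\tau$, and $\cN|_{Z_0}$ is locally free of positive rank. Choose a real point of $Z_0$ such that:
\begin{enumerate}
\item[(a)] the $G_j$ span the normal space of $S$;
\item[(b)] in regime I, the map $T^1\to(T^1/\langle G_j\rangle)^8$, $\xi\mapsto(e_1\xi,\dots,e_8\xi)$, is onto, where $e_1,\dots,e_8$ is a monomial basis of $Q$.
\end{enumerate}
For fixed $G$ these are Zariski open conditions on an irreducible variety with dense real points. Condition (a) can be met because $\min(p,\tau-1)\ge c$. For (b), note that $T^1$ has a direct summand $Q^{\ell-3}$ with $\ell-3\ge32$, while $T^1/\langle G_j\rangle$ is an arbitrary quotient of a fixed dimension, at most $4$. Assign one copy of $Q$ to each pair consisting of an $e_a$ and a basis vector of the quotient. On this copy send $e_a$ to that vector and the other $e_b$ to zero. Then (b) holds.

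There is a real $G(x,y)$ for which $jG$ is an immersion through this point, transverse to $Z_0$. For $p<\tau$ this follows from (a). For $p\ge\tau$, change $y$ linearly so that $G_j$ vanishes in $T^1$ for $j\ge\tau$. Then the $\p_{y_j}$, $j\ge\tau$, are tangent to the preimage of $S$. Take a polynomial $H$ spanning $T^1/\langle G_j\rangle$ and add $CH\sum_{j\ge\tau}y_j^2$ to $G$. This adds $2C$ times the unit matrix to the Jacobian of the remaining $p-\tau+1$ equations of $Z_0$ in these directions. A large $C$ gives transversality.

Cut $Z_0$ down to a submanifold $Z$, defined over $\R$, of codimension exactly $p-2$ and still transverse to $jG$. Let $\q$ be its ideal. All of the above persists at nearby real points of $Z$.

\begin{lem}\label{Lann}
The ideal $\op{Ann}\cN\subset\q$ contains $8(\ell-3)$ real functions with independent differentials in regime {\rm I}, and $p-\tau+1$ such functions in regime {\rm III}. In regime {\rm I}, seven of the $G^a$ generate the ideal $(G)$ along $Z$.
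\end{lem}

\begin{proof}
In regime III we may assume that $G_1,\dots,G_{\tau-1}$ are independent in $T^1$. The quotient of $\cM$ by them is generated over $\cO_\cJ$ by one polynomial $H$. In it $G_j=\omega_jH$ for $j\ge\tau$. Here $\omega_j$ can be taken to be a nonzero linear form in $G_j$ with coefficients depending on $G,G_1,\dots,G_{\tau-1}$. These functions are as required.

In regime I let $G^1,\dots,G^7$ have independent quadratic parts. The $e_b$ generate $\cO/(G^1,\dots,G^7)$ over $\cO_\cJ$. In this ring $G^a=\sum_b\omega_{ab}e_b$ for $a>7$, where $\omega_{a1},\dots,\omega_{a8}$ can be taken to be independent linear forms in $G^a$ with coefficients depending on $G^1,\dots,G^7$. Since $G^a$ kills $\cM$, we have $\sum_b\omega_{ab}\vp(e_b\xi)=0$ for all $\xi\in\cM$. By (b) and Nakayama's lemma, $(\vp(e_b\xi))_b$ is an arbitrary element of $\cN^8$. So each $\omega_{ab}$ kills $\cN$. In particular it vanishes on $Z$, which gives the last claim.
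\end{proof}

Extend $x_0$ to $\cJ$ and let $\n=(x-x_0)$. By (a), $\cM=\cL+\n\cM$, so $\vp(\n\cM)=\cN$. On the other hand $\n$ is nilpotent on $\cM/\q\cM$. Let $\eta$ be a monomial in $x-x_0$ of maximal degree such that $\vp(\eta\cM)\not\subset\q\cN$. Then
\begin{equation}\label{eta}
\eta\in\n,\qquad\vp(\eta\n\cM)\subset\q\cN,\qquad\cN':=\vp(\eta\cL)\not\subset\q\cN .
\end{equation}
Let $\cG=\op{gr}_\q\cN$, and let $\cG'$ be the $\op{gr}_\q\cO_\cJ$-submodule generated by the image of $\cN'$ in $\cG_0$. By Baire's theorem there is a real point $o\in Z$ at which all the coherent sheaves $\cG'_a$ and $\cG_a/\cG'_a$ are free over $\cO_Z$. Translating $x$, assume $x_0(o)=0$. The series $h'(z)=\sum_a\op{rank}\cG'_a\,z^a$ is rational, and it is nonzero by \eqref{eta}.

Call $G\in A\otimes\cP$ {\it admissible} if $jG(0)=o$ and $jG$ is transverse to $Z$. Then $W=(jG)^{-1}(Z)$ is a smooth surface. We keep the letters $\q,\n,\eta$ for the pull-backs. Choose $s,t\in A$ restricting to coordinates on $W$. Then $R=\C[[s,t]]\subset A$, and we define an ideal on the source by
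$$
I_G=\q O+(\alpha_1+\eta\beta_1,\dots,\alpha_4+\eta\beta_4).
$$

\begin{lem}\label{Lhilb}
Let $G$ be admissible, $M=M(g_G)$ and $N=N(g_G)$. Then $t$ is not a zero divisor on $N$, and $\sum_k\dim_\C\bigl(N/\vp(I_G^kM)\bigr)z^k$ differs from $zh'(z)\Theta(z)$ by a rational function.
\end{lem}

\begin{proof}
By transversality, the equations of the graph of $jG$ form a regular sequence on $Z\times\C^p$, and hence on each free module $\cG_a$ lifted there. So dividing by them commutes with $\op{gr}_\q$. Thus $\Gamma=\op{gr}_\q N=(jG)^*\cG$ is free over $R$, which gives the first claim. Also $\Gamma'_a=(jG)^*\cG'_a$ is a direct summand of $\Gamma_a$. It is the image of $\q^aN'$, where $N'=\vp(\eta L)$ and $L=L(g_G)$.

Let $E_k=\vp(I_G^kM)$. We prove by induction on $k$ that
\begin{equation}\label{Ek}
E_k=\q E_{k-1}+\fa^kN+\fc_kN',\qquad E_0=N .
\end{equation}
The module $E_k$ is the sum of $\q E_{k-1}$ and the modules $\vp(H(\alpha+\eta\beta)M)$, where $H$ runs over forms of degree $k$. By induction $\q E_{k-1}\supset\q\fa^{k-1}N$. By \eqref{beta} and Taylor's formula, $H(\alpha+\eta\beta)-H(\alpha)-\eta DH$ lies in $\eta^2\fa^{k-1}O$. Hence \eqref{eta} gives
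$$
\vp(H(\alpha+\eta\beta)\xi)\equiv H(\alpha)\vp(\xi)+DH\cdot\vp(\eta\xi)\pmod{\q\fa^{k-1}N}.
$$
For $\xi\in L$ the first term vanishes. For $\xi\in\n M$ the second term lies in $\q\fa^{k-1}N$. Since $M=L+\n M$, we get \eqref{Ek}.

Choose an $R$-linear splitting $N=\prod_a\Gamma_a$ of the $\q$-adic filtration. Then $(\q+\fa A)^kN=\prod_a\fa^{\max(k-a,0)}\Gamma_a$. Since $\fc_j\subset\fa^{j-1}$, formula \eqref{Ek} yields
$$
E_k/(\q+\fa A)^kN=\bigoplus_{a<k}\Gamma'_a\otimes_R\fc_{k-a}/\fa^{k-a}.
$$
The Hilbert--Samuel series of $N$ with respect to $\q+\fa A$ is rational, and Lemma \ref{Lex} finishes the proof.
\end{proof}

\subsection{Perturbations and coordinates}

\begin{lem}\label{Lpert}
Let $G$ be admissible, and let $\psi:(\C^n,0)\to X_G$ be a parametrization. For each $K'$ there is a $K$ such that every $g'$ with the same $K$-jet as $g_G\psi$ equals $g_{G'}\psi'$. Here $G'$ is admissible, $\psi'$ parametrizes $X_{G'}$, and $(G',\psi')$ agrees with $(G,\psi)$ to order $K'$. Real data give real $G'$ and $\psi'$.
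\end{lem}

\begin{proof}
The image of $(x\circ\psi,g')$ is given by equations $G+\Psi=0$, where $\Psi\in\C[[x,y]]^\rho$ has high order. Give $x$ weight $1$ and $y$ weight $\tau+1$, and let $\Psi$ have order at least $k>2\tau$. Since $(x)^\tau$ kills $T^1(G(\cdot,0))$, we can write
$$
\Psi=\p_xG\cdot\chi+EG+\delta+\Psi' .
$$
Here the vector $\chi$ and the matrix $E$ have order at least $k-\tau$, the term $\delta\in A\otimes\cP$ has order at least $k$, and $\Psi'$ has order greater than $k$. Then $(1-E)\cdot(G+\Psi)(x-\chi,y)$ equals $G+\delta$ up to terms of order greater than $k$. Repeat with $G+\delta$ in place of $G$ and pass to the limit. Admissibility depends only on the $2$-jet in $y$, so it is preserved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmodel}]
By Lemmas \ref{Lgen} and \ref{Lpert} there is a real admissible $G$ such that $g=g_G$ satisfies $\dim N(g)\le d(n,p)$. In the three regimes put
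$$
(i_0,\mu)=(4,7),\quad(4,1),\quad(i,\rho),\qquad\text{and}\quad r=(4+\mu)(3+i_0).
$$
Thus $r$ is $77$, $35$, or a number depending only on $\ell$.

The section $x=x_0$ lifts $W$ to the source. Hence $\q$ contains $n-i-2$ functions $a=(a_j)$ such that $(t,s,a,x)$ are source coordinates. The ideal $\q O$ is generated by $a$ and by $\mu$ components of $G|_W\in\C[[s,t,x]]^\rho$, which have order at least two. Adding the four elements $\alpha_j+\eta\beta_j$ to these components, we get $\gamma_1,\dots,\gamma_{4+\mu}\in\m^2$ with $I_G=(a,\gamma)$.

Let $\Omega\subset O$ be generated by the pull-backs of $\op{Ann}\cN$ and of the $\rho\times\rho$ minors of $\p_xG$. Then $\vp(\Omega M(g))=0$. The ideal $I=I_G+\Omega$ has finite codimension, because the critical set over $W$ is $\{x=x_0\}$, on which $\eta=0$.

Put $v=(s,x_1,\dots,x_{i_0})$. We choose source coordinates $(t,w,\omega,v)$ with at least $r$ functions $\omega$, all lying in $\Omega$.
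\begin{itemize}
\item In regimes I and III, the pull-back to the source loses at most $\rho$ of the independent differentials in Lemma \ref{Lann}. At least $r$ remain; in regime I this is $7\ell-28\ge77$. So we can take $a=(w,\omega)$ with exactly $r$ annihilators $\omega$.
\item In regime II let the Hessian be nondegenerate in $x_5,\dots,x_i$. Take $w=a$ and $\omega=(\p_{x_j}G)_{j>4}$. There are $-\ell-3\ge35$ of these functions.
\end{itemize}
The number $m$ of the $w$'s is $n-83$, $p-3$, or $n-i-2-r$ respectively. By Lemma \ref{Ld}(a,b) it exceeds both $d(n,p)$ and $d(n-1,p-1)$.

By prime avoidance we can therefore add to the $w_j$ real target functions of arbitrarily high order so that $N(g)/(w)N(g)$ has finite length. Then $\fb=(w)+\Omega$ has finite codimension, and $I=\fb+(\gamma)$ by Nakayama's lemma.

There are $r$ products of a $\gamma_j$ with one of the factors $1,t,v_1,\dots,v_{i_0+1}$. Add them to $r$ distinct functions $\omega$, and call the resulting collection $u$. Then $(t,w,u,v)$ are coordinates and $I=\fb+(u)$. For $\zeta$ take $s$, those $\omega$ that belong to $a$, and $\rho$ further target coordinates. This gives (P1).

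The Artinian ring $O/\fb$ is spanned by monomials in $t,v$ of bounded degree. The module $I^k/\fb I^{k-1}$ is generated over it by the monomials of degree $k$ in $\gamma$. For large $k$ we can attach each factor $t$ or $v_j$ to a different factor $\gamma$. This proves (P2).

Finally, write $g'=g_{G'}\psi'$ by Lemma \ref{Lpert}. The generators of $I_{G'}$, $\Omega'$ and $(g'^*w)$ are pull-backs of the same functions as for $G$, so they change only by terms of high order. Such a change does not affect an ideal of finite codimension. Hence $(g'^*w)+\Omega'=\fb$ and $I_{G'}+\Omega'=I$ for large $K$. Since $\vp(\Omega'M(g'))=0$, Lemma \ref{Lhilb} gives (P3) and (P4).
\end{proof}

\section{The irrational range}\label{S4}

We now prove Theorem \ref{T1}(ii). The germ $f$ will have the model $g$ as a chart of its weighted blow-up, and in this chart $\m$ will induce the ideal $tI$ on the instability module. Increase $K$ so that $\fb$ contains the $K$-th power of the maximal ideal.

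\subsection{The principal part}

Let $v_1,\dots,v_e$ be the $v$-coordinates of the model. Choose primes $b_0<\dots<b_e$ with $t^{b_0-1}\in\fb$, and put $b=\prod b_j$. On $\C^n$ use coordinates $(w,u,v_0,\dots,v_e)$, where $w,u$ have weight $1$ and $v_j$ has weight $b_j$. The chart at $x^0=(0,0,1,\dots,1)$ is
$$
\kappa:\quad w\mapsto tw,\quad u\mapsto tu,\quad v_0\mapsto t^{b_0},\quad v_j\mapsto t^{b_j}(1+v_j)\quad(j\ge1).
$$
The action of $\C^*$ is free outside the $v_j$-axes.

On the target use the coordinates $(w,y_j)$ of Section \ref{S22}. Call the last $\rho$ of the $y_j$ {\it distinguished}. Leave $\max(\ell,0)$ distinguished coordinates unmatched, and match the other $y_j$ with different source coordinates from $u,v$. By (P1) this can be done so that distinguished coordinates are matched only with $u$'s. Together with the identity on $w$, the matching defines a linear map $\pi:\C^n\to\C^p$ of maximal rank.

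Let $d_j$ be the weight of the partner of $y_j$ (or $1$ if there is none), multiplied by a large prime congruent to $1$ modulo $b$. Use one common prime $D$ for the distinguished coordinates and different primes for the others, with $D\ge d_j$ for all $j$. Then $\pi$ is equivariant under the $b$-th roots of unity, and unequal weights $d_j$ are coprime. So the target points with nontrivial stabilizer lie in coordinate subspaces of $\{w=0\}$ of dimension at most $\rho$.

Consider the affine space of weighted homogeneous maps $f_0=(w,\Phi)$ such that:
\begin{itemize}
\item on the slice $\{v_0=1\}$, the $K$-jet of $\Phi$ at $x^0$ is that of $(1,\,1+\zeta|_{t=0})$, where $\zeta$ is taken from the model;
\item on each slice $\{v_j=1\}$, the maps $f_0$ and $\pi$ have the same $1$-jet at the point of the $v_j$-axis.
\end{itemize}
Then $f_0(x^0)=y^0$. On a punctured $v_j$-axis $f_0$ has maximal rank and takes values in a coordinate axis. These values are nonzero if $n\le p$. Call these punctured axes and $\C^*\cdot x^0$ the {\it special} orbits.

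For large $d_j$ the conditions can be met. In addition, the $(p+1)$-jets of $\Phi$ along slices to any $p+1$ further nonzero orbits can be prescribed arbitrarily. For one configuration of orbits this is Serre vanishing, since the prescribed jets are equivariant under the stabilizers. The bound on the degree is uniform by Noetherianity: the set of configurations for which a given degree works is open, and it grows when the degree increases by $b$.

\begin{lem}\label{Lprin}
A generic real $f_0$ in this space has the following properties.
\begin{enumerate}
\item[(G1)] The origin is the only critical point in $f_0^{-1}(0)$.
\item[(G2)] The point $x^0$ is the only critical point in $f_0^{-1}(y^0)$.
\item[(G3)] Let $y\ne0$, $w(y)=0$ and $y\notin\C^*\cdot y^0$. If the jet of $f_0$ at some point above $y$ lies in $\Pi$, then $f_0$ is stable over $y$.
\end{enumerate}
\end{lem}

\begin{proof}
All points in question lie in $\{w=0\}$. Put $n'=n-m$ and $p'=p-m$. The special orbits do not violate (G1) or (G2), and the punctured axes carry no jets from $\Pi$. The other nonzero orbits in $\{w=0\}$ depend on $n'-1$ parameters.

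A critical zero on such an orbit imposes $p'+\max(0,n'-p')\ge n'$ conditions on $f_0$. A critical point with value in $\C^*\cdot y^0$ imposes $p'-1+\max(0,n'-p'+1)\ge n'$ conditions. This proves (G1) and (G2).

Near a point with nonzero value, $f_0$ is the product of the identity of $\C$ and a map $\bar f$ between slices, of dimensions $n-1$ and $p-1$. On a non-special orbit the jet of $\bar f$ is, up to source coordinates, that of an arbitrary unfolding with $m$ parameters. Every jet whose first $m$ components are independent is right equivalent to such an unfolding. Likewise, a jet with $m+1$ independent components is contact equivalent to the suspension of its restriction to their zero set. So the conditions $U_r$ for $\bar f$ and $\Pi$ for $f_0$ have at least their usual codimension in our space.

Fix a coordinate subspace of dimension at most $\rho$. A jet in $\Pi$ with value in this subspace imposes at least $\sigma+p'-\rho\ge n'$ conditions, by (P1). So for generic $f_0$ the point $y$ in (G3) has trivial stabilizer. The points above it then lie on pairwise distinct non-special orbits. By Lemma \ref{Lcount} for the pair $(n-1,p-1)$, unstable $r$-tuples of such orbits with a common image have expected dimension
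$$
r(n'-1)-(r-1)(p'-1)-\op{codim}U_r\le d(n-1,p-1)-m<0 .
$$
It suffices to consider $r\le p$, and (G3) follows.
\end{proof}

\subsection{The choice of the jet}

Let $f$ be $f_0$ plus terms of higher weight. There is a formal germ $\tilde f$ with $f\circ\kappa=\kappa'\circ\tilde f$, whose first component is $t'=(y_0\circ f\circ\kappa)^{1/d_0}=t+\cdots$. Prescribe the $K$-jets at $x^0$ of the terms of weights $d_j+1,\dots,d_j+K$ in $y_j\circ f$, according to the expansion of the model in powers of $t$. We then have
\begin{equation}\label{chart}
j^K\tilde f=j^Kg,\qquad j^K(t'/t)=1 .
\end{equation}
These conditions involve a finite jet of $f$. Extend it to a real polynomial $f$ as in Lemma \ref{Lgen}.

Filter $M^\circ$ and $N^\circ$ by the images of $(O_{\ge k})^p$, where $O_{\ge k}$ is the weight filtration. Let $\cM^\circ$ and $\cN^\circ$ be the Rees modules. The module $\op{gr}M^\circ$ is killed by $\m\Delta$, where $\Delta$ is the ideal of $p\times p$ minors of $df_0$ (zero if $n<p$). By (G1) the ring $\C[x]/\m\Delta$ is finite over $\cA/t\cA$. By completeness, $\cM^\circ$ and $\cN^\circ$ are finite over $\cA$. We claim that
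\begin{equation}\label{supp}
\op{supp}\cN^\circ/(t,w)\cN^\circ\subset\overline{\C^*\cdot y^0}.
\end{equation}

The support of $\cN^\circ/t\cN^\circ$ is the weighted tangent cone of the instability locus. A nonzero point $y$ of it is a limit of unstable values of the rescaled maps $f_t(x)=t^{-1}\cdot f(t\cdot x)$, which tend to $f_0$. By the choice of $f$, above each of these values there is a jet from $\Pi$. By (G1) the critical points above them stay bounded. Instability and membership in $\Pi$ are closed conditions. So $f_0$ is unstable over $y$ and has a jet from $\Pi$ above $y$. Now (G3) gives \eqref{supp}.

The module $\op{gr}N^\circ$ is a quotient of the Noetherian $\cA/t\cA$-module $(\C[x]/\m\Delta)^p$. Its relations are therefore generated by the initial forms of finitely many elements $df(\xi)+\chi\circ f$, with $\xi\in\m O^n$ and $\chi\in\m_AA^p$. These initial forms do not change if terms of sufficiently high order are added to $f$. Thus there is a finite jet of $f$ all of whose formal extensions have principal part $f_0$ and satisfy \eqref{chart} and \eqref{supp}. This is the jet in Theorem \ref{T1}(ii).

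\subsection{Computation of the Poincar\'e function}

Let $f$ be any formal extension of this jet. We first identify $\tilde N=\cN^\circ\otimes_\cA\tilde A$ with $N(\tilde f)$.

Let $\cS=\bigoplus_kO_{\ge k}$ and $\tilde O=\C[[t,w,u,v]]$. Define $\lambda:\cS\to\tilde O$ as $t'^{-k}\kappa^*$ in degree $k$. It is compatible with $\lambda:\cA\to\tilde A$ through $f$ and $\tilde f$. As in Section \ref{S22}, $\tilde O$ is the completed local ring of the weighted blow-up at the orbit of $x^0$. By (G2) this is the only point of the support of $\cM^\circ$ above the orbit of $y^0$. Hence
$$
\tilde M:=\cM^\circ\otimes_\cA\tilde A=\cM^\circ\otimes_\cS\tilde O .
$$
By exactness, $\tilde M$ and its quotient $\tilde N$ have no $t$-torsion.

After inverting $t$, the matrices $d\kappa$ and $d\kappa'$ become invertible, and $\m$ and $\m_A$ generate the unit ideal. By the chain rule, the matrix $t^D(d\kappa')^{-1}$ therefore identifies $\tilde M[1/t]$ with $M(\tilde f)[1/t]$, and $\tilde N[1/t]$ with $N(\tilde f)[1/t]$. It takes each coordinate vector field of the target to a regular field, since $D$ is the largest weight. For distinguished $j$ it takes $\p_{y_j}$ to $\p_{\zeta_j}$, and by (P1) these fields generate $M(\tilde f)$ over $\tilde O$. So $\tilde M$ is identified with the image of $M(\tilde f)$ in $M(\tilde f)[1/t]$. As $N(\tilde f)$ has no $t$-torsion by (P3), we conclude that $\tilde N=N(\tilde f)$.

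We apply Lemma \ref{Lcomp} to $\cN^\circ$, with
$$
F_k=\text{image of }\m^kO^p\subset\cN^\circ_k,\qquad E_k=\vp(I^kM(\tilde f))\subset\tilde N .
$$
On $\cS_1=\m$ the map $\lambda$ sends the coordinates $w$ and $v$ into $\fb$. By \eqref{chart} it sends $u$ to $ut/t'\equiv u\pmod\fb$. Thus $\lambda(\cS_1)\subset I$. It follows that $F$ and $E$ are $B$-modules and that $\lambda(F_k)\subset E_k$. Multiplying the distinguished fields by monomials in $u$, and using (P2) and (P3), we get for $k\gg0$
$$
E_k=\lambda(F_k)+\vp(\fb I^{k-1}M(\tilde f))=\lambda(F_k)+\sum_jw_jE_{k-1}.
$$
Together with \eqref{supp}, this verifies the assumptions of Lemma \ref{Lcomp}. By (P4), the series $\sum_k\dim_\C(\cN^\circ_k/F_k)z^k$ has the form \eqref{theta}.

The series $\sum_k\dim_\C(N^\circ/\cN^\circ_k)z^k$ is rational, because $\op{gr}N^\circ$ is finite over a weighted polynomial ring. Adding the two series and using \eqref{sk}, we see that $P(f;z)=(1-z)\sum_ks_kz^k$ has the form \eqref{theta}. Regime III involves finitely many values of $\ell$, so one $n_0$ serves for all of them. Theorem \ref{T1} is proved. \qed

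\section{Conclusion: Towards the remaining dimensions}\label{S5}

For the pairs covered by Theorem \ref{T1} we have shown that Arnold's conjecture for mappings holds if and only if $d(n,p)\le1$. This range is larger than the range of finite determinacy. On its boundary lines $p=12$ and $7p=8n-8$ we have $p=c+1<\tau$ for the classes (B) and (A). A germ transverse to such a class is unstable along a curve, and so are its perturbations of high order.

By Theorem \ref{T2} the condition $d(n,p)\le1$ is sufficient in all dimensions. We expect it to be always necessary, but we have not proved this for the finitely many pairs with $|p-n|<38$ and $n<n_0$. The restriction comes from the $r$ spare coordinates $\omega$ needed in Proposition \ref{Pmodel}. The number $n_0$ enters through Lemma \ref{Ld}(b), and we have not made it explicit.

\end{document}
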